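\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,textwidth=16.7cm,textheight=23.4cm,centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Blow-up for the repulsive Vlasov--Poisson system]
{Finite-Time Blow-Up of the Velocity Support for the Repulsive Vlasov--Poisson System in Every Dimension $d\geq5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

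\begin{document}

\begin{abstract}
For every $d\geq5$ we construct nonnegative data in $C_c^1(\R^{2d})$ for which the velocities in the repulsive Vlasov--Poisson system become unbounded in finite time. These are all the dimensions left open by the global theory. The proof first shows that the collisionless dynamics can imitate, in an arbitrarily short time, any collision that conserves mass, momentum and energy locally. Such collisions convert slow particles into fast streams. The streams form a shrinking alternating-gradient trap, and the trap delivers the slow particles needed for the later collisions.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The model and the velocity support}

A collisionless cloud of identical charges in $\R^d$ is described by a distribution function $f(t,x,v)\geq0$ that solves
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho,\qquad \rho=\int f\,dv,\qquad K(x)=\frac{x}{|\mathbb S^{d-1}||x|^d}.
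\end{equation}
The force is repulsive, and both parts of the conserved energy are positive. The function $f$ is constant along the characteristics $\dot X=V$, $\dot V=E(t,X)$. Data in $C_c^1(\R^{2d})$ determine a unique classical solution, which persists as long as
\[
R_f(t)=\sup\{|v|:(x,v)\in\supp f(t)\}
\]
stays bounded. Repulsion tends to spread the cloud. The question studied here is whether this is enough to keep $R_f$ finite.

\subsection{Previous results and the main theorem}

Classical solutions are global for $d=2$ by Ukai and Okabe \cite{UO}, and for $d=3$ by Pfaffelmoser \cite{Pf}, Lions and Perthame \cite{LP} and Schaeffer \cite{Sch}. These theorems hold for either sign of the force. For the attractive sign, Horst \cite{Ho2} proved blow-up when $d\geq4$ by a virial argument.

Repulsion gives better results. Wang \cite{Wa} recently proved that $\sup_{t\geq0}R_f(t)<\infty$ when $d=3$, and Katriadakis \cite{Ka} obtained global well-posedness when $d=4$. For $d\geq5$ the virial argument has the wrong sign for blow-up, while the conserved quantities are too weak to give global existence. The long-time theory in these dimensions assumes small data or decay of the field; see Pankavich \cite{Pa}. Three-dimensional repulsive solutions can be made arbitrarily large by focusing \cite{BCP}, but they stay regular. We know of no singular solution of \eqref{VP} from $C_c^1$ data in the literature. The analogous question for the defocusing Schr\"odinger equation was answered, for certain supercritical powers, by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}.

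We show that global regularity fails in every remaining dimension.

\begin{theorem}\label{main}
Let $d\geq5$. There is $0\leq f_0\in C_c^1(\R^{2d})$ whose classical solution of \eqref{VP} exists on $[0,1)$ and satisfies, for some $c,C>0$,
\[
c(1-t)^{-17/40}\leq R_f(t)\leq C(1-t)^{-17/40},\qquad \limsup_{t\uparrow1}\,(1-t)^2\|\rho(t)\|_\infty>0 .
\]
\end{theorem}

\begin{corollary}\label{cor}
For $d\geq5$, blow-up occurs from data in $C_c^1$ whose mass, energy and supremum are all arbitrarily small.
\end{corollary}

\begin{remark}
The data lie in the class used in \cite{Wa}. We do not obtain $C^\infty$ data, and we make no claim of stability. The construction is not available for $d=3$, so it does not decide the conjectured $t^{-3}$ decay of the density in that dimension \cite{Re}.
\end{remark}

\subsection{Scaling}

We place the singularity at $t=0$ and fix $a=23/40$. The system is invariant under
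\begin{equation}\label{scal}
f\longmapsto\lambda^{d(1-a)-2}f\big(t/\lambda,\ x/\lambda^a,\ \lambda^{1-a}v\big).
\end{equation}
The mass is multiplied by $\lambda^{ad-2}$ and the energy by $\lambda^{a(d+2)-4}$. The construction uses the inequalities
\begin{equation}\label{exps}
a(d+2)>4,\qquad d(1-a)-2>a-\tfrac12>0 .
\end{equation}
The first says that later stages need less energy than earlier ones. The second makes the initial datum $C^1$. Both hold for $d\geq5$, and no exponent $a$ satisfies both when $d\leq4$. Corollary~\ref{cor} follows from Theorem~\ref{main} by letting $\lambda\to0$ in \eqref{scal}.

\subsection{Proof strategy}

The proof has two stages. In the first, we prescribe collisions. Many small packets of particles focus at the same instant, and inside each packet the mean field changes the velocity distribution slightly. We repeat this with much smaller packets. Finitely many repetitions produce, approximately, any change that respects the local conservation laws. This is Proposition~\ref{collision}. Two facts make the repetition possible. Our packets defocus all of their own particles, so fine structure inserted later does not form caustics in the past. Also, the particles leaving a family of packets form narrow beams in velocity, and for $d\geq5$ each beam carries too little charge to disrupt the next packet.

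A collision uses only a tiny fraction of phase space. By Liouville's theorem, a particle therefore cannot take part in many collisions if $f$ is to stay bounded. In the second stage we arrange that each particle takes part in only one. Until then it is stored near the origin by an oscillating quadrupole field. The stored cloud has size about $|t|^{1/2}$ and speed about $|t|^{-1/2}$, and it loses no volume. The field is produced by fast streams that pass the origin at distance about $|t|^a$. Since $a>1/2$, the trap shrinks faster than the cloud and regularly releases a part of it. Each released part undergoes a collision and becomes the stream of a much later stage. A fixed point argument closes this loop.

Several ideas are borrowed. Confinement by oscillating quadrupoles is due to Paul \cite{Paul}. The density with uniform projections in Lemma~\ref{event} is that of Kapchinskij and Vladimirskij \cite{KV}. Defocusing excludes conjugate points as it does in dispersing billiards \cite{Si}, and kinetic solutions are written as superpositions of cold fluids as in \cite{Gr}. The insertion of ever finer perturbations is in the spirit of convex integration \cite{DS}. The plan of a mechanism that builds a smaller copy of itself comes from Tao \cite{Tao}.

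Section~\ref{s2} contains the basic estimates and the elementary collision. Section~\ref{s3} proves Proposition~\ref{collision}. Section~\ref{s4} constructs the trap and proves Theorem~\ref{main}.

\section{Preparations}\label{s2}

\subsection{Basic estimates}

Throughout, $d\geq5$, $\beta=1/10$ and $\gamma=1/100$. We write $\|u\|_{C^\beta}=\max\{\|u\|_\infty,[u]_\beta\}$, and $\Pi_\xi$ denotes the orthogonal projection onto $\xi^\perp$. For $E=K*\rho$ and $r>0$, the classical Schauder estimates give
\begin{equation}\label{sch}
|\nabla E(x)|\leq C\Big(\|\rho\|_\infty+r^\beta[\rho]_\beta+\int_{|x-y|>r}\frac{|\rho(y)|}{|x-y|^d}\,dy\Big),\qquad[\nabla E]_\beta\leq C[\rho]_\beta .
\end{equation}
Their local versions, applied on unit balls and dyadic shells, give
\begin{equation}\label{wsch}
\|\la y\ra^2E\|_\infty+\|\la y\ra^{5/2}\nabla E\|_{C^\gamma}\leq C\|\la y\ra^3\rho\|_{C^\gamma}.
\end{equation}

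We shall also add an external field $G$ to the force in \eqref{VP}. On a fixed bounded time interval, let $\mathcal G$ be the set of gradient fields that are supported in a fixed ball and satisfy a fixed bound in $L^2_tC^3_x$. With the weak topology, $\mathcal G$ is a compact metric space. We use two known facts. Their proofs are unaffected by $G$.
\begin{itemize}
\item[(F1)] Nonnegative $C_c^1$ data determine a unique solution in both time directions, which continues while its velocities stay bounded \cite{Ho1}.
\item[(F2)] If $\rho_1,\rho_2$ are the images of one measure $\mu$ under maps $X_1,X_2$, then
\[
\|K*(\rho_1-\rho_2)\|_{L^2}\leq\max_j\|\rho_j\|_\infty^{1/2}\,\|X_1-X_2\|_{L^2(\mu)} .
\]
Consequently a weak solution with bounded density is determined by its value at one time \cite{Lo}.
\end{itemize}
The flows in (F1) are bounded in $C^{1,1/2}$. By compactness and uniqueness, the solution in $C^1$ and its flow in $C^{1,\beta}$ depend continuously on the data and on $G\in\mathcal G$.

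We measure velocity distributions by
\[
\|\nu\|_\flat=\sup r^{-5/2}\Big|\int\varphi\Big(\frac{v-w}{r}\Big)\nu(v)\,dv\Big|,
\]
where $w\in\R^d$, $0<r\leq1$, and $\varphi$ is $1$-Lipschitz and supported in the unit ball. Multiplication by a bounded Lipschitz function is bounded in this norm. If $\nu\geq0$, then $\int_{B(w,r)}\nu\leq C\|\nu\|_\flat r^{5/2}$ for $r\leq1$.

\subsection{Sheets and elementary collisions}

A \emph{sheet} is a measure $p(v)\,dv$ carried by a graph $x=\Xi(v)$ over a ball. Here $D\Xi$ is symmetric, and the weight $p\geq0$ is in $C^\beta(\R^d)$ and vanishes outside the ball. Graphs over other domains, containing a uniform neighbourhood of $\supp p$, are cut into sheets by a partition of unity. Let $X(t,v)$ be the position at time $t$ of the particle with parameter $v$. Then $J=\partial_vX$ solves the Jacobi equation
\[
\ddot J=HJ,\qquad H=\text{gradient of the total force at }X(t,v).
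\]
While $X(t,\cdot)$ is a diffeomorphism, the spatial density of the sheet is $p/|\det J|$. All forces are gradients, so $H$ and $\dot JJ^{-1}$ are symmetric.

A bounded function $F\geq0$ is \emph{outgoing with constant $M$} if it is a sum of at most $M$ superpositions of sheets of the following kind. For some $L\in[0,M]$ and some measure $\pi$ on the labels $\alpha$, the graphs are $x=x_\alpha+L\Xi_\alpha(v)$ with $|x_\alpha|,|v|\leq M$, and
\begin{gather*}
\|\Xi_\alpha\|_{C^{1,\beta}}+\|p_\alpha\|_{C^\beta}\leq M,\qquad D\Xi_\alpha\geq M^{-1},\qquad LD\Xi_\alpha\leq1,\\
\pi\{\alpha:x_\alpha\in B(x,r)\}\leq M(r+L)^d\quad\text{for all }x,r.
\end{gather*}
It is \emph{incoming} if the same holds with the graphs $x=x_\alpha-L\Xi_\alpha(v)$. Taking $L=0$ shows that every nonnegative compactly supported function in $L^\infty_xC^\beta_v$ is both outgoing and incoming.

The first lemma controls sheets that spread from nearby vertices. It also holds with time reversed.

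\begin{lemma}\label{cones}
Suppose that at time $s>0$ a $C_c^1$ solution with external field $G\in\mathcal G$ is a superposition of sheets $x=x_\alpha+s\Xi_\alpha(v)$, with $|x_\alpha|,|v|\leq M$ and
\[
\|\Xi_\alpha\|_{C^{1,\beta}}+\|p_\alpha\|_{C^\beta}\leq M,\qquad\|\Xi_\alpha-\mathrm{id}\|_{C^1}\leq\lambda,\qquad\pi\{x_\alpha\in B(x,r)\}\leq M(r+h)^d .
\]
There are $\tau_0,C>0$, depending only on $M$ and $\mathcal G$, with the following property. If $s$ and $\lambda'=\lambda+h^ds^{2-d}$ are at most $\tau_0$, the solution exists on $[s,\tau_0]$, and there
\begin{gather}
\|\rho\|_\infty+t^\beta[\rho]_\beta\leq C\big(1+(h/t)^d\big),\qquad
\|\nabla E\|_\infty+t^\beta[\nabla E]_\beta\leq C\big(|\log t|+(h/t)^d\big),\label{c1}\\
\|(X-x_\alpha)/t-\mathrm{id}\|_{C^1}+\|V-\mathrm{id}\|_{C^1}\leq C(\lambda'+t^{1/2}),\qquad[J/t]_\beta+[\dot J]_\beta\leq C.\label{c2}
\end{gather}
\end{lemma}

\begin{proof}
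Assume up to time $t$ that $|J/t-I|\leq1/2$, that $[J/t]_\beta\leq M+1$, and that the speeds are at most $M+1$. Each sheet then projects injectively into $B(x_\alpha,Ct)$, and its density satisfies $\|\rho_\alpha\|_\infty+t^\beta[\rho_\alpha]_\beta\leq Ct^{-d}$. Integration in $\pi$ gives the first bound in \eqref{c1}. It also gives $\int_{B(x,r)}\rho\leq C(r+h)^d$ for $r\geq t$. The second bound follows from \eqref{sch}, and likewise $\|E\|_\infty\leq C(1+h^dt^{1-d})$. Therefore
\[
\int_s^t\big(\|E\|_\infty+t'\|\nabla E\|_\infty+t'^{1+\beta}[\nabla E]_\beta\big)\,dt'\leq C(t+h^ds^{2-d}),
\]
and the corresponding integral for $G$ is at most $Ct^{1/2}$. We insert these bounds in $\dot V=E+G$ and in
\[
J(t)=sD\Xi_\alpha+(t-s)I+\int_s^t(t-t')HJ\,dt' .
\]
Gronwall's inequality gives \eqref{c2} and improves the assumptions if $\tau_0$ is small.
\end{proof}

The second lemma provides one collision. Fix a smooth radial probability density $\nu_0$ that is positive exactly on the open unit ball $B_1$.

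\begin{lemma}\label{event}
There are a probability density $\chi\in C_c^\infty(\R^d)$, a matrix $B$, a number $\eps>0$ and a function $0\leq\nu_1\in C_c^\beta(B_2)$ with the following properties.
\begin{itemize}
\item[(i)] The function $\nu_1$ is positive on a ball $B_{1+c}$ with $c>0$. The difference $\nu_1-\nu_0$ has zero mass and zero momentum. The matrix $S=\int v\otimes v\,(\nu_1-\nu_0)\,dv$ is trace free and nonzero.
\item[(ii)] Let $0\leq\nu\in C^1$ be supported in $\overline{B_1}$, and let $\|\nu-\nu_0\|_\flat$ and $1/A$ be small. Then the solution $g$ of \eqref{VP} with
\[
g(-A,y,v)=\eps\chi(y+Av-Bv)\,\nu(v)
\]
exists on $[-A,A]$, with speeds at most $3/2$. Let $H$ be the field gradient along a characteristic in its support, extended by zero. If $\int\la t\ra|\widetilde H-H|\,dt\leq\eps^2$, then
\begin{equation}\label{defoc}
\int\xi\cdot\widetilde H\xi\,dt\geq-\frac14\int|\dot\xi|^2dt\qquad\text{for every path }\xi .
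\end{equation}
\item[(iii)] The function $\eps^{-1}g(A)$ is a superposition, with label measure $\nu$, of graphs $y=A\Xi(v)$ with weights $p$, where $\|\Xi\|_{C^{1,\beta}}+\|p\|_{C^\beta}\leq C$ and $\|\Xi-\mathrm{id}\|_{C^1}\leq CA^{-1/4}$. Its velocity marginal $\nu^A$ tends uniformly to $\nu_1$ as $\|\nu-\nu_0\|_\flat\to0$ and $A\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1. The first-order deflection.}
Let $\chi$ be the probability density proportional to $(1-|y|^2)_+^{-1/2}$, mollified radially at a small scale $\varsigma$. Its projection $\chi_\perp$ onto a hyperplane is radial and bounded uniformly in $\varsigma$, and it is constant on the disc of radius $1-\varsigma$. Let $\mathcal E$ be the $(d-1)$-dimensional Coulomb field of $\chi_\perp$. Since $\chi_\perp$ is radial, $D\mathcal E$ is bounded uniformly in $\varsigma$. On that disc, $\mathcal E(p)=c_1p$ with $c_1>0$ independent of $\varsigma$.

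Take $B$ symmetric and not scalar, with $|B|\leq\varsigma$. Let $E^0$ be the field of the free solution $\chi(y-tv-Bv)\nu_0(v)$. With $\zeta=v-v'$, its impulse along a free trajectory is
\[
k(z,v)=\int_\R E^0(t,z+Bv+tv)\,dt=\int\frac{\nu_0(v')}{|\zeta|}\,\mathcal E\big(\Pi_\zeta(z+B\zeta)\big)\,dv'.
\]
Let $|z|\leq1+2\varsigma$ and $|v|\leq1$. The argument of $\mathcal E$ lies in the disc, except for a set of directions $\zeta$ of measure $O(\sqrt\varsigma)$. Hence, for small $\varsigma$,
\begin{equation}\label{twist}
\partial_zk=c_1\int\frac{\nu_0(v')}{|\zeta|}\Pi_\zeta\,dv'+O(\sqrt\varsigma)\geq cI,\qquad|k(0,v)|\leq C\varsigma .
\end{equation}
We fix such a $\varsigma$. In particular $k(B_1,v)$ contains a fixed ball about the origin. Exchanging $v$ and $v'$ gives
\begin{equation}\label{aniso}
2\iint Bv\cdot k\;\chi\,\nu_0\,dz\,dv=\iint\frac{\nu_0(v)\nu_0(v')}{|\zeta|}\,B\zeta\cdot(\mathcal E*\chi_\perp)(\Pi_\zeta B\zeta)\,dv\,dv'>0,
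\end{equation}
because $\mathcal E*\chi_\perp$ is a radial outward field.

\smallskip
\emph{Step 2. A priori bounds.}
Let $Y(t;z,v)$ be the characteristic with $Y(-A)=z+Bv-Av$ and $\dot Y(-A)=v$. The labels $(z,v)$ are distributed by $\eps\chi(z)\nu(v)$. In this proof $J=\partial_zY$. Assume up to some time that
\begin{equation}\label{boot}
\|E(t)\|_{C^{1,\beta}}\leq C_1\eps\la t\ra^{-9/4}.
\end{equation}
Put $t^+=\max(t,0)$ and $\Lambda=1+\eps t^+$. Since $\beta<1/4$, Gronwall's inequality gives, for small $\eps$ and with constants depending on $C_1$,
\[
|Y-z-Bv-tv|+\|J-I\|_{C^\beta_z}\leq C\eps(1+t^+),\qquad\Big|J-I-t^+\int_{-A}^tH\,dt'\Big|\leq C\eps\Lambda .
\]
For $t\leq\eps^{-1/2}$ the first bound is small. Now let $\eps\to0$, $\nu\to\nu_0$ and $A\to\infty$. Then $\eps^{-1}E\to E^0$ weakly, and so locally in $C^1$ by \eqref{boot}. Thus, uniformly in the labels and in $t\geq\eps^{-1/2}$,
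\begin{equation}\label{born}
\eps^{-1}\int_{-A}^tE(t',Y)\,dt'\to k,\qquad\eps^{-1}\int_{-A}^tH\,dt'\to\partial_zk .
\end{equation}
By \eqref{twist} we have $\xi\cdot J\xi\geq c\Lambda|\xi|^2$ at all times. The particles with a given $v$ therefore project injectively into $B(tv,C\Lambda)$, with a density whose $C^\beta$ norm is at most $C\Lambda^{-d}$. Since $\int_{B(w,r)}\nu\leq Cr^{5/2}$, we obtain
\[
\|\rho(t)\|_{C^\beta}\leq C\eps\la t\ra^{-5/2},\qquad\int_{B(y,r)}\rho(t)\leq C\eps\,(r/\la t\ra)^{5/2}\quad(r\geq1).
\]
Hence $\|E(t)\|_{C^{1,\beta}}\leq C\eps\la t\ra^{-5/2}$. For $t\leq\eps^{-1/2}$ this constant does not depend on $C_1$. For later times it is absorbed by the spare factor $\la t\ra^{-1/4}$. This improves \eqref{boot} if $C_1$ is large and $\eps$ is small.

For \eqref{defoc}, note that $\int\widetilde H\geq c\eps I$ and $\int\la t\ra|\widetilde H|\leq C\eps$. Since $|\xi(t)-\xi(0)|\leq|t|^{1/2}\|\dot\xi\|_2$,
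\[
\int\xi\cdot\widetilde H\xi\geq c\eps|\xi(0)|^2-C\eps|\xi(0)|\,\|\dot\xi\|_2-C\eps\|\dot\xi\|_2^2\geq-C\eps\|\dot\xi\|_2^2 .
\]
This proves (ii) for small $\eps$, which we now fix.

\smallskip
\emph{Step 3. The outgoing distribution.}
The matrix $\dot J(A)=\int HJ$ is close to $\eps\partial_zk$ and is bounded in $C^\beta_z$. Moreover $Y(A)-A\dot Y(A)=O(1)$ and $J(A)-A\dot J(A)=O(A^{3/4})$. We can thus use $\dot Y(A)$ as the parameter in place of $z$. This gives the graphs in (iii) and a $C^\beta$ bound on $\nu^A$.

As $\nu\to\nu_0$ and $A\to\infty$, subsequences converge to solutions on $\R$ whose labels are distributed by $\eps\chi\nu_0$ and whose characteristics are asymptotic to $z+Bv+tv$ as $t\to-\infty$. Let $D(t)$ be the $L^2$ distance between the characteristics of two such solutions. By (F2),
\[
D(t)\leq C\int_{-\infty}^t(t-t')\la t'\ra^{-9/4}D(t')\,dt'.
\]
Since $D$ is bounded for $t\leq0$, it vanishes. So the limit is unique, and $\nu^A$ converges uniformly to a function $\nu_1$.

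The potential energy at $t=\pm A$ tends to zero. Hence $\nu_1$ and $\nu_0$ have the same mass, momentum and kinetic energy. By \eqref{aniso} and \eqref{born}, $\tr(BS)>0$. By \eqref{twist} and \eqref{born}, the final velocities of the particles with label $v$ cover a ball $B(v,c\eps)$ with positive density. This proves (i).
\end{proof}

\section{Prescribed Collisions}\label{s3}

Let $t_c\neq0$, let $U$ be an open ball, and let $W$ be a bounded connected open set. Put
\[
\Omega^+=\{(x,v):x\in U,\ x-t_cv\in W\},
\]
and let $\Omega^-\subset\Omega^+$ be open. An \emph{outgoing state} is a pair $(t,F)$, where $t\geq t_c$ is near $t_c$ and $F$ is outgoing and compactly supported in $\Omega^+$. We write $(t_k,F_k)\rightsquigarrow(t,F)$ if $t_k\to t$, if $F_k\to F$ weakly as measures, and if the $F_k$ have a common constant $M$ and a common compact support in $\Omega^+$. Incoming states and their convergence are defined in the same way, with $t=t_c$ and with $\Omega^-$.

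Let $\N^+$ and $\N^-$ be real functionals on outgoing and incoming states that are upper semicontinuous for $\rightsquigarrow$. In Section~\ref{s4} they will measure the density after and before the collision.

\begin{proposition}\label{collision}
Let $0\leq f^\pm\in C_c^\infty(\Omega^\pm)$ satisfy $\int(f^+-f^-)(1,v,|v|^2)\,dv=0$ for every $x$. Suppose that the spatial support of $f^+-f^-$ lies in an open ball $U_1\Subset U$, and that $f^-(x,0)>0$ on $\overline{U_1}$. For every $\theta>0$ there are $t_+\in(t_c,t_c+\theta)$ and nonnegative solutions $f=f[G]$ on $[t_c,t_+]$, one for each $G\in\mathcal G$, with these properties.
\begin{itemize}
\item[(a)] The map $G\mapsto f[G]$ is continuous into $C_tC^1_{x,v}$. The supports lie in a fixed compact subset of $\Omega^+$, and at time $t_c$ in a fixed compact subset of $\Omega^-$.
\item[(b)] $\N^-(t_c,f(t_c))<\N^-(t_c,f^-)+\theta$ and $\N^+(t_+,f(t_+))<\N^+(t_c,f^+)+\theta$.
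\item[(c)] $\sup_x\|f(t_+,x,\cdot)-f^+(x,\cdot)\|_\flat<\theta$.
\end{itemize}
\end{proposition}

Call $0\leq\bar F\in C_c^\infty(\Omega^+)$ \emph{attainable} if, for every $\theta$ and every upper semicontinuous $\N^+$, there are solutions satisfying (a)--(c) with $\bar F$ in place of $f^+$, together with the following condition. Along every characteristic in their supports,
\begin{equation}\label{index}
Q(\xi):=\int_{t_c}^{t_+}\big(|\dot\xi|^2+\xi\cdot H\xi\big)dt\geq|\xi(t_c)|^2+c\int_{t_c}^{t_+}|\dot\xi|^2dt\qquad\text{whenever }\xi(t_+)=0,
\end{equation}
with $c>0$ independent of $G$ and of the characteristic. The function $f^-$ is attainable: solve with data $f^-$ for a short time.

For $r>0$ and $O\in O(d)$, put $\nu^{r,O}(v)=r^{-d}\nu(O^{-1}v/r)$. For $0\leq q\in C_c^\infty(\R^{2d})$, a \emph{move} is the replacement
\[
\bar F\longmapsto\bar F'=\bar F+q*(\nu_1-\nu_0)^{r,O},
\]
where the convolution is in velocity. The move is \emph{admissible} if $\supp q+\{0\}\times\overline{B_{2r}}\subset\Omega^+$ and if $q*\nu_0^{r,O}<\bar F$ on $\supp q+\{0\}\times\overline{B_r}$.

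\begin{lemma}\label{onemove}
An admissible move takes attainable functions to attainable functions.
\end{lemma}

\begin{proof}
We take $r=1$ and $O=I$. In general one uses the rotated and rescaled version of Lemma~\ref{event}.

\smallskip
\emph{Step 1. The new data.}
Put $m=1-(q*\nu_0)/\bar F$, with $m=1$ where the numerator vanishes, and put $\bar N=q*\nu_1$. Then $m$ is smooth, $0\leq m\leq1$, and $\bar F'=m\bar F+\bar N$. For a large constant $C_q$, let $\mathcal C_\lambda$ be the set of functions $N\geq0$ supported in $\supp q+\{0\}\times\overline{B_2}$ with
\[
\|N\|_{L_x^\infty C_v^\beta}\leq C_q,\qquad\|N-\bar N\|_\infty\leq\lambda .
\]
This set is compact for $\rightsquigarrow$. Hence
\[
\widetilde\N(t,F)=\sup_{N\in\mathcal C_\lambda}\N^+(t,mF+N)
\]
is upper semicontinuous, and $\widetilde\N(t_c,\bar F)<\N^+(t_c,\bar F')+\theta/2$ for small $\lambda$. We apply the attainability of $\bar F$ with $\widetilde\N$ and a tolerance $\theta'\ll\lambda\ll\theta$. Let $f=f[G]$ be the resulting solutions. We translate time so that they live on $[t_-,0]$, and we put $F=f(0)$. Constants $C_F$ may depend on this compact family.

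For small $b$ define $h$ and $r_b$ by
\[
h^d=\eps b^{d-2},\qquad r_b=h^{1+1/d},\qquad\text{so that }b\ll r_b\ll h .
\]
Choose points $(x_i,w_i)\in\supp q$ such that the $x_i$ are $ch$-separated and $h^d\sum_i\delta_{(x_i,w_i)}\to q$ weakly as $b\to0$. Let $0\leq\omega\leq1$ be a cutoff at scale $r_b$ that vanishes within distance $r_b$ of the points $x_i$ and equals one beyond distance $2r_b$. Put
\begin{gather*}
\nu_i(v)=\nu_0(v)\,\frac{F(x_i,w_i+v)}{\bar F(x_i,w_i+v)},\\
\Phi(x,v)=\omega(x)\,mF(x,v)+\sum_i\eps b^{-2}\chi\Big(\frac{x-x_i}{b}-B(v-w_i)\Big)\nu_i(v-w_i).
\end{gather*}
Then $\|\nu_i-\nu_0\|_\flat\leq C\theta'$, and $\Phi\to F$ weakly as $b\to0$. We call the terms of the sum \emph{packets} and the remaining particles \emph{spectators}. The new solution $\hat f[G]$ is defined by
\[
\hat f(-Ab,x,v)=\Phi(x+Abv,v),
\]
and we shall use it on $[t_-,L]$.

We take a sequence of parameters with $L\to0$, $A\to\infty$ and $b\to0$. In each term $b$ is chosen last and is so small that the errors below which vanish with $b$ for fixed $L$ and $A$ also vanish along the sequence. It suffices to verify the required properties eventually along any convergent sequence of fields $G$. By compactness of $\mathcal G$, one term of the sequence of parameters then works for every $G$. Continuity in $G$ follows from the explicit form of $\Phi$.

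\smallskip
\emph{Step 2. Times near zero.}
Consider $|t|\leq Ab$. While the speeds are bounded, the $i$th packet stays within $CAb$ of $x_i$. The spectators have bounded density and stay at distance at least $r_b/2$ from the points $x_i$. In the variables
\[
\big(t/b,\ (x-x_i-tw_i)/b,\ v-w_i\big)
\]
the $i$th packet has the data of Lemma~\ref{event} with $\nu=\nu_i$. In these variables the field acting on it from the other packets, the spectators and $G$ tends to zero in $L^1_tC^2$ as $b\to0$, uniformly in $i$. Its flow therefore approaches that of Lemma~\ref{event} in $C^{1,\beta}$.

The spectator density has Lipschitz constant $O(1/r_b)$. At the spectators we thus have $|E|\leq C_F$ and $|\nabla E|+r_b^\beta[\nabla E]_\beta\leq C_F/h$. Since $Ab/r_b\to0$, their sheets remain the free cones $x=x_\alpha+tv$, up to errors that are $o(Ab)$ in $C^{1,\beta}$. These estimates keep the speeds bounded, so the solution exists for $|t|\leq Ab$.

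At time $-Ab$, the whole solution is a superposition of exact cones, with weights bounded in $C^1$ by $C_F$. At time $Ab$, it consists of the spectator cones and the graphs of Lemma~\ref{event}(iii). In both cases Lemma~\ref{cones} applies, with $s=Ab$, with $M=C_F$, and with $\lambda'\to0$, since $h^ds^{2-d}=\eps A^{2-d}$. Thus $\hat f$ exists on $[-\tau_0,\tau_0]$, where $0<\tau_0<|t_-|$ depends only on $F$.

\smallskip
\emph{Step 3. The past.}
By \eqref{c1} and \eqref{c2}, every weak limit of $\hat f$ on $[-\tau_0,0)$ is a solution with bounded density that tends to $F$ as $t\uparrow0$. By (F2) it equals $f$. The H\"older bounds then give $\hat E(t)\to E(t)$ in $C^1$ for $t<0$. The sheets converge in $C^1$ to cones of the old flow, formed by characteristics that meet at one point at time $0$.

Condition \eqref{index} excludes conjugate points. So the Jacobi matrices of the old cones are invertible on $[t_-,-\tau_0]$, uniformly near the support. Continue $\hat f$ backwards as long as $\int\|\hat E-E\|_{C^1}dt$, taken from $-\tau_0$, stays below a small constant. The new sheets then project diffeomorphically on parameter balls of a fixed radius. By \eqref{sch},
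\[
\|\hat\rho(t)\|_{C^\beta}\leq C_F\big(1+\sup_\alpha[J_\alpha(t)]_\beta\big),\qquad[J_\alpha(t)]_\beta+[\dot J_\alpha(t)]_\beta\leq C_F+C_F\int_t^{-\tau_0}\|\hat\rho\|_{C^\beta}\,dt'.
\]
Gronwall's inequality bounds these quantities along the sequence. Compactness and (F2) again give $\hat E\to E$ in $C^1$. The small constant is therefore never reached, and $\hat f$ exists on $[t_-,0]$. Its characteristics there converge uniformly to old ones on $[t_-,-\tau]$ for every $\tau>0$. Together with Step 2, this gives the support properties in (a).

A Jacobi field of the old flow with $\xi(0)=0$ satisfies $Q(\xi)=-\xi\cdot\dot\xi(t_-)$. By \eqref{index}, the new sheets therefore satisfy $I\leq-\dot JJ^{-1}\leq C_FI$ at time $t_-$. Hence $\hat f(t_-)$ is incoming with a constant that is bounded along the sequence, and $\hat f(t_-)\rightsquigarrow f(t_-)$. The first inequality in (b) persists.

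\smallskip
\emph{Step 4. Absence of conjugate points.}
Fix a small $\tau<\tau_0$ and let $\xi(L)=0$. We claim that
\begin{equation}\label{half}
\int_{-\tau}^L\xi\cdot H\xi\,dt\geq-\frac12\int_{-\tau}^L|\dot\xi|^2dt .
\end{equation}
For a packet particle, rescale the part of $H$ with $|t|\leq h$ by $b$. By Step 2 and \eqref{c1}, it differs from the function in Lemma~\ref{event}(ii) by $C_FA^{2-d}+o(1)$ in $L^1(\la t\ra dt)$. So the scale-invariant inequality \eqref{defoc} applies to it. The remaining part of $H$ has integral at most $C_F\tau^{1/2}$, and $\|\xi\|_\infty^2\leq2\tau\|\dot\xi\|_2^2$.

A spectator stays at distance $r_b/2$ from all packets while $|t|\leq cr_b$, and there $|\nabla E|\leq C_F/h$. For larger $|t|$ we use \eqref{c1}. Since $r_b/h=h^dr_b^{1-d}=h^{1/d}$, its entire $H$ has integral at most $C_F\tau^{1/2}+o(1)$. This proves \eqref{half}.

On $[t_-,-\tau]$ the new quadratic forms converge to old ones. Apply \eqref{index} to $\xi-\xi(-\tau)$, extended by zero. The part of the new form over this interval is then at least
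\[
|\xi(t_-)|^2+\frac c2\int_{t_-}^{-\tau}|\dot\xi|^2dt-C_F|\xi(-\tau)|^2,
\]
with $C_F$ independent of $\tau$. The last term is absorbed by \eqref{half}, because $|\xi(-\tau)|^2\leq2\tau\int_{-\tau}^L|\dot\xi|^2$. Thus \eqref{index} holds for $\hat f$.

\smallskip
\emph{Step 5. The outgoing state.}
By \eqref{c2}, $\hat f(L)$ is outgoing with a constant that is bounded along the sequence. Along a subsequence it converges weakly to $mF+N$, where $N$ is the limit of $h^d\sum_i\delta_{x_i}\otimes\nu_i^A(\cdot-w_i)$. By Lemma~\ref{event}(iii), $N\in\mathcal C_\lambda$ if $\theta'$ is small. Upper semicontinuity gives the second inequality in (b).

It remains to prove (c). By \eqref{c2}, a sheet passing through $x$ at time $L$ has velocity $(x-x_\alpha)/L+o(1)$ there, and $\det J=L^d(1+o(1))$. For a Lipschitz function $\varphi$, the packets therefore contribute
\[
\frac{h^d}{L^d}\sum_i\nu_i^A\Big(\frac{x-x_i}L-w_i\Big)\varphi\Big(\frac{x-x_i}L\Big)+o(1)
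\]
to $\int\hat f(L,x,v)\varphi(v)\,dv$. This is a Riemann sum, and it equals $\int\bar N(x,v)\varphi\,dv+O(\lambda)\int|\varphi|+o(1)$. In the same way the spectators contribute $\int mF(x,v)\varphi\,dv+o(1)$. All errors are uniform in $x$. This controls the norm $\|\cdot\|_\flat$ at radii $r\geq r_1$, for any fixed $r_1$.

Now let $r\leq r_1$. The spectator part of $\hat f(L,x,\cdot)$ is at most $F(x,\cdot)+o(1)$. Its integral over a ball of radius $r$ is thus at most $C\theta'r^{5/2}+Cr^d$.

Consider two packet particles that are at $x$ at time $L$, with velocities in one ball of radius $r$. By \eqref{c1}, their distance at time $h$ is at most $4Lr$. Hence at most $C(1+Lr/h)^d$ packets contribute to this ball, each with density at most $Ch^dL^{-d}$. These constants do not depend on $F$. For $r\geq h/L$ the total is at most $Cr^d$. For $r\leq h/L$ we also use $\hat f\leq C_Fb^{-2}$, and the total is at most
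\begin{equation}\label{dim}
\min\big\{Cb^{d-2}L^{-d},\ C_Fb^{-2}r^d\big\}\leq C_{F,L}\,b^{d-9/2}r^{5/2}.
\end{equation}
Since $d\geq5$, the coefficient tends to zero with $b$. Choosing $r_1$ small proves (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{collision}]
Call a function \emph{reachable} if it is obtained from $f^-$ by finitely many admissible moves. By Lemma~\ref{onemove} and upper semicontinuity, it suffices to approximate $f^+$ in $C^1$ by reachable functions with a common compact support in $\Omega^+$. Admissibility is preserved if $\bar F$ and $q$ are multiplied by the same positive constant. It is also preserved if a nonnegative function is added to $\bar F$. In particular the reachable functions form a convex set.

Choose a connected open set $W_1\Subset W$ such that
\[
\Omega_1=\{x\in U_1,\ x-t_cv\in W_1\}
\]
contains $\supp(f^+-f^-)$. We first find a reachable $F_1$ that is positive on $\overline{\Omega_1}$. For $x\in\overline{U_1}$, let $V_x$ be the open set of $v$ such that some reachable function is positive at $(x,v)$. It contains $0$. Suppose that $\overline{B(w,r)}\subset V_x$ and $\{x\}\times\overline{B(w,2r)}\subset\Omega^+$. By convexity, a single reachable function is positive near $\{x\}\times\overline{B(w,r)}$. Moves with $q$ small and concentrated near $(x,w)$ show, by Lemma~\ref{event}(i), that $B(w,(1+c)r)\subset V_x$. The fibres of $\Omega^+$ are connected, so $V_x$ is the whole fibre. Compactness and convexity now give $F_1$.

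Next let $\mathcal V$ be the $C^1$ closure of the finite sums of increments $q*(\nu_1-\nu_0)^{r,O}$ with $\supp q+\{0\}\times\overline{B_{2r}}\subset\Omega_1$. Dividing an increment by $r^2/2$ and letting $r\to0$ shows that $\tr(OSO^TD_v^2q)\in\mathcal V$. The matrices $OSO^T$ have average zero and span the trace-free symmetric matrices, so the convex cone that they generate is this whole space. Hence $\mathcal V$ contains the linear span of all functions $\tr(S'D^2_vq)$, with $S'$ trace free and $q\in C_c^\infty(\Omega_1)$.

A distribution $u$ on $\Omega_1$ that annihilates this span satisfies $D_v^2u=\mu I$ for some distribution $\mu$. Differentiating once more gives $\nabla_v\mu=0$. In the coordinates $(x,x-t_cv)$ the set $\Omega_1$ is a product with connected fibres. Therefore
\[
u=u_0(x)+u_1(x)\cdot v+u_2(x)|v|^2,
\]
and $u$ annihilates $f^+-f^-$. By the Hahn--Banach theorem, $f^+-f^-\in\mathcal V$.

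For $0<\lambda<1$, the function $\lambda F_1+(1-\lambda)f^-$ is reachable. The segment joining it to $\lambda F_1+(1-\lambda)f^+$ is bounded below on $\overline{\Omega_1}$ by a positive constant. Approximate $(1-\lambda)(f^+-f^-)$ by a finite sum of increments, with a $C^1$ error much smaller than this constant. Divide each increment by a large integer $n$, and apply the whole list $n$ times. Every one of these moves is admissible. Letting the error and $\lambda$ tend to zero completes the proof.
\end{proof}

\section{Estimates Along Characteristics in a Shrinking Trap}\label{s4}

\subsection{The trap}

Put $\kappa=1/100$.

\begin{lemma}\label{floquet}
There are smooth $1$-periodic functions $\psi_1,\dots,\psi_d$, with means in $(0,\kappa]$ and with $\psi_i(0)<1/2$, such that $\mathcal A=\diag(\psi_i'+\psi_i^2-\frac14)$ is trace free and vanishes near the integers.
\end{lemma}

\begin{proof}
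Let $0\leq\vartheta\leq1$ be smooth and $1$-periodic, vanishing near the integers and equal to one outside a small set. With $k=\kappa/2$, the equation
\[
p'=\tfrac14-p^2-(\tfrac14-k^2)\vartheta^2
\]
leaves $[k,1/2]$ invariant, so it has a periodic solution there. This solution is uniformly close to $k$ if the exceptional set is small. Put
\[
\psi_i(\tau)=p(\tau)+(\tfrac12-2k^2)^{1/2}\vartheta(\tau)\cos2\pi(j\tau+i/d).
\]
The cosines have sum zero and their squares have sum $d/2$. Hence $\tr\mathcal A=0$, and $\mathcal A=0$ where $\vartheta$ vanishes identically. For a large integer $j$, the mean of each $\psi_i$ is close to that of $p$.
\end{proof}

In the variables $\tau=\log|t|$ and $\xi=|t|^{1/2}z$, the equation $\ddot\xi=t^{-2}\mathcal A\xi$ becomes $z''=(\frac14+\mathcal A)z$. It has the solutions $\exp\int\psi_i$, so its Floquet exponents lie in $[-\kappa,\kappa]$.

Let $P$ be a large integer. Put $\sigma=e^{-P}$ and
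\[
I_n=[-\sigma^n,-\sigma^{n+1}),\qquad R(t)=\sigma^{(a-1/2)n}|t|^{1/2}\quad\text{for }t\in I_n,\ n\in\mathbb Z .
\]
Thus $R(t)$ is comparable to $|t|^a$, with constants depending on $P$. Let $\mathcal D_n$ be the scaling \eqref{scal} with $\lambda=\sigma^n$, acting also on densities.

We now realize the field $t^{-2}\mathcal Ax$ by hollow tubes of charge. Fix a unit vector $e$ and nonzero functions $0\leq\phi\in C_c^\infty(B(-e,1/10))$ and $0\leq\zeta\in C_c^\infty((2,3))$. Let $\mathcal Q_\omega$ be the orthogonal projection from the trace-free symmetric matrices onto those that annihilate $\omega$. If $\mathcal Q_\omega B=0$ for an open set of $\omega$, then the form $B$ is scalar on every hyperplane, and so $B=0$. Hence $\int\phi\,\mathcal Q_\omega\,d\omega$ is invertible. For $y\perp\omega$ and $\tilde y=y/|s|^{1/2}$, define
\[
\Gamma(s,y,\omega)=s^{-2}\vartheta_0(\log|s|)\,\phi(\omega)\,\zeta(|\tilde y|)\big(C_0+\tilde y\cdot(\mathcal Q_\omega B(\log|s|))\tilde y\big),\qquad s<0,
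\]
and put
\[
\rho_0^*(t,x)=\int\Gamma(t,\Pi_\omega x,\omega)\,d\omega,\qquad\rho_n^*=\mathcal D_n\rho_0^*,\qquad\rho^*=\sum_{n\in\mathbb Z}\rho_n^* .
\]
Here $0\leq\vartheta_0\in C_c^\infty((-P,0))$ equals one on $\supp\mathcal A\cap[-P,0]$. Inside the tube with direction $\omega$, the radial part creates no field. The quadrupole part creates a fixed negative multiple of $t^{-2}\phi\,(\mathcal Q_\omega B)x$. We can therefore choose the matrix function $B$ so that
\begin{equation}\label{cavity}
K*\rho^*(t,x)=t^{-2}\mathcal A(\log|t|)\,x\qquad\text{for }|x|<2R(t).
\end{equation}
We then choose $C_0$ so that $\Gamma\geq0$.

Define
\[
\|\rho\|_t=t^2\big\|\la y\ra^3\rho(R(t)y)\big\|_{C^\gamma},\qquad|\rho|_t=t^2\big\|\la y\ra^3\rho(R(t)y)\big\|_\infty .
\]
The directions of the tubes that contain a given point $R(t)y$ have measure $O(\la y\ra^{1-d})$. Hence $\|\rho^*\|_t\leq C$, independently of $P$. For $0<\eta\leq1$, let
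\[
\mathcal K=\Big\{\rho:\ \int_{I_n}\|\rho-\rho^*\|_t^2\,\frac{dt}{|t|}\leq\eta^2\text{ for every }n\in\mathbb Z\Big\}.
\]
This set is convex and invariant under every $\mathcal D_n$. It is compact and metrizable in the weak topology of $L^2_{\rm loc}$. For $\rho\in\mathcal K$ and $E=K*\rho$, estimate \eqref{wsch} gives, with $w=\la x/R(t)\ra^{-1}$,
\begin{equation}\label{field}
|E|\leq C\|\rho\|_t\,Rt^{-2}w^2,\qquad|\nabla E|+R^\gamma[\nabla E]_\gamma\leq C\|\rho\|_t\,t^{-2}w^{5/2}.
\end{equation}
The seminorm is taken over $B(x,(R+|x|)/2)$. On every unit interval of $\tau$, the $L^2(d\tau)$ norm of $\|\rho\|_t$ is bounded independently of $P$.

\subsection{One generation of particles}

We describe the particles that will supply $\rho^*_0$. Their speed will be of order $1/\delta$, and they leave the trap $N$ periods earlier. The parameters are chosen in the order $P,\eta,\delta,N$, with $P,N$ large and $\eta,\delta$ small. Put
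\begin{gather*}
t_e=-\sigma^{-N},\qquad\ell=\sigma^{-aN-1/40},\qquad t_c=-\delta\ell,\qquad u=\frac{\ell}{100|t_e|},\\
U=B(\ell e,\ell/5),\qquad W=B_{2\ell}\setminus\Big(\overline{B_{\sigma/2\delta}}\cup\{|z|\leq\ell/2,\ z\cdot e\geq0\}\Big).
\end{gather*}
The set $W$ is connected. For large $N$ we have $1\ll|t_c|\ll|t_e|$ and $u\ll1$. Define $\Omega^+$ as in Section~\ref{s3}, and put $\Omega^-=U\times B_u$. Speeds in $\Omega^+$ are at most $4/\delta$. Unless stated otherwise, constants may now depend on $P$, but not on $\delta$, $N$ or $\rho\in\mathcal K$.

\begin{lemma}\label{future}
Let a characteristic of $E$ start from $(x,v)\in\Omega^+$ at a time $t_1\in[t_c,t_c+\delta^2]$. Put $x^0=x-t_cv$ and $T=\delta|x^0|$. On $[t_1,0)$,
\begin{gather*}
|X-x^0-tv|\leq C\delta^{1/2}T^a,\qquad|V-v|\leq C\delta^{1/2},\qquad\int_{t_1}^0|t|\big(|\nabla E|+[\nabla E]_\gamma\big)dt\leq C\delta^{1/2}.
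\end{gather*}
The seminorm is over a ball of fixed radius about $X(t)$. If $T\leq2$, then also
\[
\int_{t_1}^0\big(\la t\ra|E|+\la t\ra^2|\nabla E|\big)dt\leq C\delta^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $\sigma/2\leq T\leq2|t_c|$. Consider first the line $z(t)=x^0+tv$.
\begin{itemize}
\item If $|t|\leq T/10$, then $|z|\geq T/2\delta$.
\item If $|t|\geq10T$, then $|v|\geq0.7/\delta$, and so $|z|\geq|t|/2\delta$.
\item If $T/10\leq|t|\leq10T$, then either $|v|\geq1/4\delta$, or $|z|\geq\ell/2\geq T/4\delta$.
\end{itemize}
Thus $w\leq C\delta|t|^a/\max(|t|,T)$ in the first two ranges, while $\int w^4\,dt/|t|\leq C\delta$ over the third. We insert these bounds in \eqref{field} and use Cauchy--Schwarz on unit intervals of $\tau$. The resulting geometric series converge, because $1<3a<2$ and
\[
\tfrac52(1-a)>1,\qquad\tfrac52a-a\gamma>1 .
\]
This gives the asserted integral bounds along $z$, together with $\int|t||E|\,dt\leq C\delta^{1/2}T^a$ and $\int|E|\,dt\leq C\delta^{1/2}$. Since $t-s\leq|s|$ for $s\leq t<0$, the resulting deviation from $z$ is at most $C\delta^{1/2}T^a$. This is much smaller than $R(t)+|z(t)|$ at all times. So the values of $w$ along $X$ and along $z$ are comparable, and a continuity argument finishes the proof.
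\end{proof}

\begin{lemma}\label{past}
Let a characteristic of $E$ start from $\Omega^-$ at time $t_c$.
\begin{itemize}
\item[(i)] On $[t_e,0)$ we have $|X-\ell e|\leq\ell/4$ and $|V|\leq2u$. Moreover $|t_e|\int_{t_e}^0|\nabla E|\,dt\leq C\sigma^{1/16}$, with $C$ independent of $P$.
\item[(ii)] For $t\leq t_e$ we have $|X|\leq R(t)$ and $|tV|\leq CR(t)$. For every Jacobi field, $|t|^{-1/2}(|\xi|+|t\dot\xi|)$ changes between $t_e$ and $t$ by a factor at most $C(t/t_e)^{2\kappa}$.
\item[(iii)] Let $\dot J(t_c)=I$ and $J(t_c)=-\Sigma$, with $\Sigma$ symmetric and $0\leq\Sigma\leq1$. Then $J(t)$ is invertible for $t<t_c$, and $|J(s)\xi|\leq C|J(t)\xi|$ for $t\leq s\leq t_c$. For $t\leq t_e$ we have $|J(t)\xi|\geq c|t\,t_e|^{1/2}|\xi|$.
\end{itemize}
Part (iii) also holds if $H$ is averaged over the segment between two such characteristics.
\end{lemma}

\begin{proof}
For $t_e\leq t<0$ we have $R(t)\leq\sigma^{1/40}\ell\,(t/t_e)^{1/2}$. While $|X|\geq\ell/2$, estimate \eqref{field} therefore gives
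\[
\int_{t_e}^0|E|\,dt\leq C\sigma^{3/40}\frac{\ell}{|t_e|},\qquad\int_{t_e}^0|\nabla E|\,dt\leq\frac{C\sigma^{1/16}}{|t_e|},
\]
with constants independent of $P$. This proves (i) for large $P$.

For $t\leq t_e$ we use \eqref{cavity}, and we treat the field of $\rho-\rho^*$ as a forcing term. Since $a>1/2+\kappa$, Duhamel's formula gives, as long as $|X|\leq R$,
\[
|X|+|tV|\leq C'\ell\,(t/t_e)^{1/2+\kappa}+C\eta R(t),
\]
with $C'$ independent of $P$. On $I_{-N-j}$, $j\geq1$, the first term is at most
\[
C'\sigma^{(3/40-\kappa)j-1/40}R(t)\leq C'\sigma^{1/25}R(t).
\]
So the characteristic stays in $|x|\leq R(t)$ if $P$ is large and $\eta$ is small. There $t^2H=\mathcal A+\mathcal R$, where $\mathcal R$ has $L^1$ norm $O(\eta)$ on unit intervals of $\tau$. Gronwall's inequality gives the rest of (ii).

For (iii), put $\mathsf S(t)=t-t_c-\Sigma$. By (i), $J\mathsf S^{-1}$ and $\dot J$ are close to $I$ on $[t_e,t_c)$. Hence $t\dot JJ^{-1}$ is close to $I$ at $t_e$. With $\psi=\diag(\psi_i)$, the matrix $\Psi=t\dot JJ^{-1}-\frac12-\psi$ solves
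\begin{equation}\label{ric}
\frac{d\Psi}{d\tau}=-\psi\Psi-\Psi\psi-\Psi^2+\mathcal R .
\end{equation}
Its initial value is close to the positive definite matrix $\frac12-\psi(0)$. When $\mathcal R=0$, the inverse $Z=\Psi^{-1}$ solves $Z'=Z\psi+\psi Z+I$, so $\Psi$ decays exponentially. The linearization at $\Psi=0$ is exponentially stable, because the means of the $\psi_i$ are positive. For small $\eta$ it follows that $\Psi$ stays bounded, and that it is as small as we wish after a bounded interval of $\tau$. Now $|t|^{-1/2}J$ solves the linear equation with matrix $\psi+\Psi$. Therefore $|J(t)\xi|\geq c(t/s)^{1/2}|J(s)\xi|$ for $t\leq s\leq t_e$. This proves (iii). The bounds on $H$ were obtained in convex regions, so they also hold for the averages.
\end{proof}

We now choose the states before and after the collision. With $\omega=\delta v$, the function
\[
f^{\rm s}(t,x,v)=\delta^d\,\Gamma\big(t-\delta x\cdot\omega/|\omega|^2,\ \Pi_\omega x,\ \omega\big)
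\]
solves the free transport equation. It describes a stream whose particles pass the origin during $I_0$. On its support, $x-tv=y+|s|\omega/\delta$ with $|y|\leq3$ and $\sigma<|s|<1$. Thus $f^{\rm s}(t_c)$ is supported in $\Omega^+$, with $T\leq2$ and $x\in B(\ell e,\ell/8)$.

Let $\varphi_k$ run through $1,v_1,\dots,v_d,|v|^2$. Choose $\mu_k\in C_c^\infty(B_{1/4})$ with $\int\varphi_j\mu_k=\delta_{jk}$. The functions $q_k(x)=\int\varphi_k(v/u)f^{\rm s}(t_c,x,v)\,dv$ satisfy
\[
|q_k|+\ell|\nabla q_k|\leq C_\delta\ell^{-d}u^{-2},
\]
as one sees by using $x-t_cv$ as the variable of integration. Let $0\leq\chi_0\in C_c^\infty(B(e,1/5)\times B_1)$ equal one on $B(e,1/6)\times B_{1/2}$. Put
\[
f^{\rm w}=\varrho\,u^{-d}\chi_0(x/\ell,v/u),\qquad f^+=f^{\rm w}+f^{\rm s}(t_c),\qquad f^-=f^{\rm w}+\sum_kq_k(x)u^{-d}\mu_k(v/u).
\]
Here $\varrho=C_\delta\ell^{-d}u^{-2}$, with $C_\delta$ so large that $f^-\geq f^{\rm w}/2$. These functions satisfy the hypotheses of Proposition~\ref{collision}, with $U_1=B(\ell e,\ell/7)$. The first inequality in \eqref{exps} makes the slow particles dilute:
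\begin{equation}\label{dilute}
\varrho\,t_e^2\leq C_\delta\,\ell^{4/a-d-2}\leq C_\delta\,\ell^{-1/23}.
\end{equation}

Given a state $(t_1,F)$ and $\rho\in\mathcal K$, let $\rho_F(t)$ be the density obtained by transporting $F$ from time $t_1$ with the field $K*\rho$. Put $\Theta(t)=\max(|t|,|t|^{-1})^{1/100}$. For a large constant $C_2$, put $\mu_+=C_2\delta^{1/2}$ and $\mu_-=C_2$. Define
\[
\N^\pm(t_1,F)=\sup_{\rho\in\mathcal K}\Big(\int\max\big\{\|\rho_F-\rho_0^*\|_t,\ \mu_\pm R^\gamma|\rho_F|_t\big\}^2\,\Theta^2\,\frac{dt}{|t|}\Big)^{1/2}.
\]
The integral is over $(t_1,0)$ for $\N^+$ and over $(-\infty,t_c)$ for $\N^-$. The second entry in the maximum accounts for oscillations caused by the roughness of the field, which do not disappear in weak limits.

\begin{proposition}\label{func}
The functionals $\N^\pm$ are finite and upper semicontinuous. Moreover,
\[
\N^+(t_c,f^+)+\N^-(t_c,f^-)\leq C\delta^{1/4}+C_\delta\,\ell^{-1/100}.
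\]
\end{proposition}

\begin{proof}
\emph{Step 1. Transport of sheets.}
Let $F$ be outgoing or incoming with constant $M$. In this step, constants with the index $M$ may depend on all the parameters and on the compact set that contains $\supp F$, but not on $\rho\in\mathcal K$. We claim that for $t\neq t_1$ and $r=|x-x'|\leq c_{M,t}$,
\begin{equation}\label{ess}
|\rho_F(t,x)-\rho_F(t,x')|\leq\mu_\pm\,\rho_F(t,x)\,r^\gamma+C_{M,t}\,r^\beta .
\end{equation}

Cut the sheets into small pieces that lie in $\Omega^\pm$. In the outgoing case put $\mathsf S(t)=t-t_1+LD\Xi$. Then
\[
J(t)=\mathsf S(t)+\int_{t_1}^t(t-s)HJ\,ds,\qquad|\mathsf S(s)\mathsf S(t)^{-1}|\leq1,\qquad t-s\leq|s| .
\]
Lemma~\ref{future} gives $|J\mathsf S^{-1}-I|\leq C\delta^{1/2}$. So each piece projects injectively, and two of its characteristics that arrive at distance $r$ were always at distance at most $Cr$. Subtracting their integral equations shows that their values of $\log\det J$ differ by at most $C\delta^{1/2}r^\gamma+C_{M,t}r^\beta$. Their weights differ by at most $C_{M,t}r^\beta$. Integration over the sheets proves \eqref{ess}.

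In the incoming case, Lemma~\ref{past}(iii) gives the injectivity and the bound $Cr$. On $[t_e,t_c]$ we argue as before. For $t\leq t_e$ we have $\frac{d}{d\tau}\log|\det J|=\tr(\frac12+\psi+\Psi)$. By \eqref{ric}, the difference of two solutions $\Psi$ solves an exponentially stable linear equation, with forcing at most $C\|\rho\|_t(r/R)^\gamma$. This forcing has integral at most $Cr^\gamma$, and \eqref{ess} follows again.

We also need an integrable majorant. For bounded $s=|t-t_1|$, each sheet lies in a ball of radius $C_M(s+L)$ about $x_\alpha$ and has density at most $C_M(s+L)^{-d}$. As $t\uparrow0$, the $C^\gamma$ norm and the support of $\rho_F$ stay bounded, so $\|\rho_F\|_t\leq C_Mt^2R^{-3}$. As $t\to-\infty$, the support lies in $|x|\leq R$, and $\|\rho_F\|_{C^\gamma}\leq C_M|t|^{-d/2}$ by Lemma~\ref{past}. Altogether,
\begin{equation}\label{major}
\|\rho_F\|_t+R^\gamma|\rho_F|_t\leq C_M\big(1+|t-t_1|^{-\gamma}\big)\min(|t|,|t|^{-1})^{1/4}.
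\end{equation}

\smallskip
\emph{Step 2. Semicontinuity.}
Let $(t_k,F_k)\rightsquigarrow(t_1,F)$, and fix $t\neq t_1$. The flows are uniformly Lipschitz for $\rho\in\mathcal K$, so $\rho_{F_k}(t)-\rho_F(t)\to0$ weakly, uniformly in $\rho$. By equicontinuity the convergence holds in the supremum norm. H\"older quotients at distances larger than $r_0$ therefore converge. At smaller distances, \eqref{ess} bounds their contribution to $\|\rho_{F_k}-\rho_0^*\|_t$ by
\[
\mu_\pm R^\gamma|\rho_{F_k}|_t+C_{M,t}\,r_0^{\beta-\gamma}.
\]
Let $r_0\to0$. The maximum in the definition of $\N^\pm$ is thus upper semicontinuous at each time, uniformly in $\rho$. The majorant \eqref{major} allows us to integrate in time.

\smallskip
\emph{Step 3. The stream.}
As a function of $(x-tv,v)$, the free stream $f^{\rm s}$ has $C^1$ norm $O(\delta^d)$. By the last estimate of Lemma~\ref{future}, the flow in these variables is $O(\delta^{1/2})$-close to the identity in $C^1$ near the support. The transported stream therefore differs from $f^{\rm s}$ by $O(\delta^{d+1/2})$, and its $x$-gradient is $O(\delta^d)$. At each $x$, its velocity support has measure at most $C\delta^{-d}\la x\ra^{1-d}$. Its density $\rho^{\rm s}$ consequently satisfies
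\[
\rho^{\rm s}+|\nabla\rho^{\rm s}|\leq C\la x\ra^{1-d},\qquad|\rho^{\rm s}-\rho_0^*|\leq C(\delta^{1/2}+\delta|x|)\la x\ra^{1-d}.
\]
For $|t|\notin[\sigma/4,4]$ we have $\rho_0^*=0$, and $|x|\geq c\max(1,|t|)/\delta$ on the support of $\rho^{\rm s}$. Since $d\geq5$, interpolation gives
\[
\|\rho^{\rm s}-\rho_0^*\|_t+\mu_+R^\gamma|\rho^{\rm s}|_t\leq C\delta^{1/4}\min(|t|,|t|^{-1})^{1/4}.
\]

\smallskip
\emph{Step 4. The slow particles.}
Let $\rho'$ be the transported density of $f^{\rm w}$ or of $f^-$. By Lemma~\ref{past}(i) and (ii), the speeds are at most $Cu$ and
\[
\|\rho'\|_\infty+\ell\|\nabla\rho'\|_\infty\leq C_\delta\varrho
\]
at all times. For $t\leq t_e$, write $f^-$ as a superposition of the sheets $x=\mathrm{const}$. Lemma~\ref{past}(iii) then improves the first bound to $\|\rho'\|_\infty\leq C_\delta\varrho\,(t/t_e)^{-d/2}$. The support lies in $|x|\leq2\ell$ for $t\geq t_e$, and in $|x|\leq R(t)$ for $t\leq t_e$. Interpolation and $2-3a>1/4$ give
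\[
\|\rho'\|_t\leq C_\delta\,\varrho\,t_e^2\,\min(t/t_e,\,t_e/t)^{1/4}.
\]
The weights $\Theta$ and $R^\gamma$ cost a factor $C|t_e|^{1/100}\ell^\gamma$ after integration. Since $|t_e|\leq C\ell^{40/23}$, estimate \eqref{dilute} bounds the result by $C_\delta\ell^{-1/100}$.
\end{proof}

\subsection{Closing the construction}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1. The fixed point.}
For $\rho\in\mathcal K$ and $t\in[t_c,t_c+1]$, take the potential of the part of $\rho$ outside $B(\ell e,3\ell/10)$. Multiply it by a cutoff that equals one on $U$ and is supported in $B(\ell e,\ell/4)$. Let $G[\rho]$ be minus the gradient of the product. These fields lie in a set $\mathcal G$ as in Section~\ref{s2}, and they depend continuously on $\rho$.

Apply Proposition~\ref{collision} with this $\mathcal G$, with the functionals $\N^\pm$, and with a small $\theta<\delta^2$. Let $\mathsf f[\rho]$ be the solution with external field $G[\rho]$ on $[t_c,t_+]$. Extend it to all $t<0$ by transport with the field $K*\rho$. Let $\mathsf r[\rho]$ be its density, except that on $[t_c,t_+]$ we mollify this density radially at scale $\ell/20$. By Newton's theorem, the mollification does not change its field outside $B(\ell e,\ell/4)$. The mass is bounded independently of $\theta$ by (c), so the mollified density is bounded in $C^1$ independently of $\theta$.

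Proposition~\ref{func} and (b) now give, for all $\rho\in\mathcal K$ and $j\in\mathbb Z$,
\begin{equation}\label{final}
\Big(\int_{I_j}\|\mathsf r[\rho]-\rho_0^*\|_t^2\frac{dt}{|t|}\Big)^{1/2}\leq C\sigma^{|j|/100}\big(\delta^{1/4}+C_\delta\ell^{-1/100}+C_{\delta,N}\theta^{1/2}\big).
\end{equation}
We choose $\delta$, then $N$, then $\theta$, so that the sum of the right sides over $j$ is at most $\eta$. Then
\[
\mathcal T\rho=\sum_{n<0}\rho_n^*+\sum_{n\geq0}\mathcal D_n\,\mathsf r[\mathcal D_{-n}\rho]
\]
maps $\mathcal K$ into itself. If $\rho_k\to\rho$ weakly in $\mathcal K$, the flows converge locally uniformly, and the collisions converge by (a). The tails of the sum are uniformly small by \eqref{final}. So $\mathcal T$ is continuous, and the Schauder--Tychonoff theorem gives a fixed point $\rho$. Put
\[
f^{(n)}=\mathcal D_n\,\mathsf f[\mathcal D_{-n}\rho],\qquad f=\sum_{n\geq0}f^{(n)}\quad\text{on }[-1,0).
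\]
The auxiliary densities $\rho_n^*$ with $n<0$ vanish on this interval.

\smallskip
\emph{Step 2. The sum solves the system.}
The collision intervals $\sigma^n[t_c,t_+]$ are disjoint. We claim that during the $n$th of them, all the other generations stay outside $\sigma^{an}B(\ell e,3\ell/10)$. By scaling we may take $n=0$.

A later generation has not yet collided. By Lemma~\ref{past} it lies in $|x|\leq\max(2\sigma^a\ell,R(t))$, and this radius is less than $\ell/2$. For an earlier generation we rescale again. We must show that a characteristic from $\Omega^+$ avoids $\sigma^{ak}B(\ell e,3\ell/10)$ at times $t\in\sigma^k[t_c,t_+]$, for every $k\geq1$. At such times Lemma~\ref{future} gives
\[
|X-x^0|\leq4\sigma^k\ell+|x^0|/100 .
\]
If $X$ were in that ball, we would have $|x^0|\leq\ell/2$ and $x^0\cdot e>0$. This contradicts $x^0\in W$.

It follows that during each collision the external field, on the support of the colliding generation, is exactly the field of the other generations. The other generations in turn are unaffected by the mollification. Hence every $f^{(n)}$ is transported on $[-1,0)$ by the field of $\int f\,dv$.

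\smallskip
\emph{Step 3. Regularity and blow-up.}
The collision data are bounded in $C^1$, uniformly in $G$. Fix a compact subinterval of $[-1,0)$. For large $n$, generation $n$ is inside the trap throughout this subinterval. By Lemma~\ref{past}(ii) its support is bounded uniformly in $n$. The same lemma and \eqref{scal} give
\[
\|f^{(n)}(t)\|_{C^1}\leq C\,\sigma^{n\left(d(1-a)-2-(a-1/2)-2\kappa\right)}\leq C\,\sigma^{3n/100}.
\]
The series therefore converges in $C^1$, and $f$ is a compactly supported classical solution of \eqref{VP} on $[-1,0)$.

While a generation is in the trap, its speeds are at most $CR(t)/|t|\leq C|t|^{a-1}$. After generation $n$ has left the trap, we have $|t|\leq C\sigma^n$, and its speeds are at most $C\sigma^{n(a-1)}$. Thus $R_f(t)\leq C|t|^{a-1}$. On the other hand, by (c) and Lemma~\ref{future}, generation $n$ contains particles with speed at least $\sigma^{n(a-1)}/4\delta$ throughout $I_n$. Hence $R_f(t)\geq c|t|^{a-1}$.

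Finally, $\rho\in\mathcal K$ and $\eta$ is small. So each $I_n$ contains a time, outside the short collision intervals, at which $t^2\|\rho(t)\|_\infty\geq c$. Since $a-1=-17/40$, the theorem follows with $f_0=f(-1)$, after a translation of time.
\end{proof}

\end{document}
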